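\documentclass[12pt]{amsart}
\usepackage{fullpage,amsmath,amssymb,amsthm}

\newtheorem{definition}{Definition}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{remark}[lemma]{Remark}
\numberwithin{equation}{section}

\newcommand{\rr}{\mathbb{R}}
\newcommand{\zz}{\mathbb{Z}}
\newcommand{\Sy}{\mathbf{S}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\eps}{\epsilon}
\newcommand{\geS}{\geq_{\Sigma}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\conv}{\operatorname{Conv}}
\newcommand{\sgn}{\operatorname{sgn}}
\newcommand{\cost}{\operatorname{cost}}

\begin{document}
\title{Polyhedral approximation and the block size of semidefinite lifts.}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a convex body described by $M$ linear matrix inequalities of size $r$ is within $\eps$ of a polytope described exactly by $M\cdot{\rm poly}(r,\log(M/\eps))$ inequalities of the same size. We also prove that, for $r\geq 2$, approximating the positive semidefinite matrices of size $r+1$ requires $\eps^{-\Omega(1)}$ inequalities of size $r$. Consequently every increase of the block size from $r\geq 2$ to $r+1$ gives exponential savings, already for polytopes of fixed dimension. The lower bound extends to tensor products, Homs and symmetric powers of polyhedral cones.
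\end{abstract}

\maketitle

\section{Introduction}

Velasco~\cite{V} linearizes polynomial optimization problems on a convex set by passing to its tensor or symmetric powers. This is useful when the new set has a small description, and he considers two classes of candidates: polyhedra and SDR sets (projections of spectrahedra). The first class is closed under his functors. The methods of Scheiderer~\cite{S} and Fawzi~\cite{F3} have since shown that the second is not. One therefore works with approximations, whose cost depends on the number of linear matrix inequalities and on their size, the \emph{block size}.

What do larger blocks buy, and do polytopes ever benefit from them? For curved sets a good deal is known. Fawzi~\cite{F1} and Averkov~\cite{Av} proved that the PSD cone of size $r+1$ has no exact description with blocks of size $r$, and in growing dimension there are exponential lower bounds for approximating spectrahedra with small blocks~\cite{BFPS,F2,SP}. These results do not produce a polytope for which large blocks help. The cut polytope is hard for every fixed block size~\cite{FP}, but it is also hard for unrestricted semidefinite programs~\cite{LRS}. Finding polytopes with a large gap is a problem posed in~\cite[Section 9]{FGPRT}. The best published gap that we know is due to Fawzi, Saunderson and Parrilo~\cite{FSP}: semidefinite size $O(d\log d)$ against linear size $\Omega(d^2)$.

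Our main result is that \emph{polytopes are as expressive as arbitrary compact SDR sets}, up to an exponentially small error and a polynomial factor in size. Every lower bound for approximating an SDR set thus becomes a lower bound for a polytope with a small exact description. We also prove such a lower bound at every block size. The article is arranged as follows:
\begin{enumerate}
\item In Section~\ref{Lifts} we define the least number $N_r(K)$ of blocks of size $r$ which describe a convex set $K$, and recall its basic properties.
\item In Sections~\ref{Grid} and~\ref{Poly} we prove the approximation theorem. This takes two steps:
\begin{enumerate}
\item We construct a fine grid on which the minimum of every well-conditioned quadric, after a fixed small perturbation, has a short certificate (Theorem~\ref{grid}).
\item We deduce that every convex body $K$ with $N_r(K)=M$ is within $\eps$ of a polytope $P$ with $N_r(P)\leq M\,(r+\log(M/\eps))^{O(1)}$ (Theorem~\ref{main}). The dimension is arbitrary. For $r=2$ this follows from the theorem of Ben-Tal and Nemirovski~\cite{BN}.
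\end{enumerate}
\item In Section~\ref{Lower} we prove a quantitative form of the theorems of Fawzi and Averkov. In at least two variables, moment matrices of size $r+1$ cannot be approximated within $\eps$ by fewer than $\eps^{-\Omega(1)}$ blocks of size $r$ (Theorem~\ref{lower}).
\item In Section~\ref{Functors} we combine the two results. For every $r\geq 2$ we obtain polytopes $P_m$ of fixed dimension with
\[N_{r+1}(P_m)=m^{O(1)}\qquad\text{and}\qquad N_r(P_m)=2^{\Theta(m)}.\]
We also show that tensor products can multiply the block size needed for a short description of a polyhedral cone (Theorem~\ref{hier}).
\end{enumerate}
Our polytopes depend on a random choice, and we make no attempt to optimize exponents. We leave one question open: is there an exponential gap between block sizes $r$ and $r+1$, for every $r\geq 2$, among $\{0,1\}$-polytopes?

\subsection*{Preliminaries} We write $\Sy^r$ for the real symmetric $r\times r$ matrices, $\Sy^r_+$ for the PSD cone and $\langle A,B\rangle=\tr(AB)$. Logarithms are in base two. Lebesgue measure and cardinality are both denoted $|\cdot|$. As in~\cite{V}, $C_1\otimes C_2$ is the cone generated by the tensors $c_1\otimes c_2$ with $c_i\in C_i$, $\Sym^k(C)$ is the cone generated by the products of $k$ elements of $C$, and $\Hom(C_1,C_2)$ is the cone of linear maps sending $C_1$ into $C_2$.

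\section{Lifts of real convex sets.}\label{Lifts}

\begin{definition} An {\bf $(r,N)$-lift} of a convex set $K$ is a description
\[K=\pi\left(\{y\in U: L_1(y)\succeq 0,\dots,L_N(y)\succeq 0\}\right),\]
where $U$ is a finite-dimensional affine space and the maps $\pi$ and $L_i:U\rightarrow \Sy^r$ are affine. Let $N_r(K)$ be the least $N\geq 1$ for which there is such a lift, or $\infty$ if there is none.
\end{definition}

Smaller blocks can be padded with an identity matrix, so $N_r$ is nonincreasing in $r$. It does not increase under affine images or preimages, and it is subadditive under intersections. Homogenizing a lift shows that passing from a compact set to the cone over it costs at most one block. The next lemma is standard; see~\cite{GPT} for factorizations and~\cite{BDP} for rescaling.

\begin{lemma}\label{basic} Let $K$ have an $(r,N)$-lift and let $\mathcal{X}\subseteq \Sy^r_+$ be a finite set with positive definite sum.
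\begin{enumerate}
\item\label{fact} There are matrices $A_i(x),B_i(f)\in\Sy^r_+$, $0\leq i\leq N$, such that $f(x)=\sum_i\langle A_i(x),B_i(f)\rangle$ for all $x\in K$ and all affine functions $f$ nonnegative on $K$. If $K$ is a cone then $N_r(K^*)\leq N+1$.
\item\label{scale} After a congruence $X\mapsto GXG^T$ we have $I\in\conv(\mathcal{X})$ and $\tr X\leq r$ for all $X\in\mathcal{X}$.
\end{enumerate}
\end{lemma}
\begin{proof} (\ref{fact}.) Replace $U$ by the affine hull of the feasible set and compress each $L_i$ to its range at a relative interior point. The lift is now strictly feasible. By semidefinite duality $f\geq 0$ on $K$ iff $f\circ\pi=c+\sum\langle L_i,B_i\rangle$ for some $c\geq0$ and $B_i\succeq 0$. Both claims follow. (\ref{scale}.) Move a maximizer of the determinant on $\conv(\mathcal{X})$ to $I$. The derivative of the determinant at $I$ in the direction $X-I$ is $\tr X-r$, and it must be nonpositive.
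\end{proof}

\section{Minimizing quadrics on a grid.}\label{Grid}

\begin{definition} A polynomial $q(x)=x^TQx+2u^Tx+u_0$ on $\rr^n$ is {\bf $\delta$-admissible} if $\delta I\preceq Q\preceq I$ and $|u_i|\leq 1$ for $1\leq i\leq n$.
\end{definition}

\begin{theorem}\label{grid} There is an absolute constant $C$ with the following property. For $n\geq 1$ and $0<\delta\leq 1/2$ there are a set $G\subseteq\rr^n$ with $\log|G|\leq Cn^2(n+\log\frac1\delta)$, a function $h:G\rightarrow\rr_+$ and a family $\mathcal{Z}$ of at most $(n+\log\frac1\delta)^C$ subsets of $G$ such that every $\delta$-admissible $q$ satisfies:
\begin{enumerate}
\item\label{close} $\min_G(q+h)\leq \min_{\rr^n}q+\delta$.
\item\label{cert} If $\lambda\leq\min_G(q+h)$ then $q+h-\lambda$ belongs to the cone $\Sigma$ of functions on $G$ of the form $\sum_{Z\in\mathcal{Z}}1_Z\,q_Z$, where each $q_Z$ is a polynomial of degree at most two which is nonnegative on $\rr^n$.
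\end{enumerate}
\end{theorem}

The grid is much finer in each coordinate than in the previous one, so $q$ can be minimized one coordinate at a time. The difficulty is that exponentially many branches of this search may be nearly tied. The perturbation $h$ leaves only polynomially many, and the certificate follows them by their residues modulo a small integer. Several ingredients are classical: the enumeration tree of Fincke and Pohst~\cite{FiP}, isolation by random weights~\cite{MVV}, fingerprints~\cite{KR}, linear certificates for dynamic programs~\cite{MRC} and carry-free signed digits~\cite{Avi}.

\subsection{The tree of near minimizers.} Let $\beta=10^4$. Decreasing $\delta$ we may assume that $D:=1/\delta$ is a power of $\beta$. For a positive integer $\ell$ put
\begin{gather*}
\Lambda=\beta^{\ell},\qquad \tau_j=\Lambda^{-j},\qquad k=20n^3\ell,\qquad R=14n^2k^2,\qquad E=3n^2\ell,\\
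\gamma=(24\cdot 25^n\beta RD)^{-1},\qquad \gamma_j=\gamma\tau_j^2,
\end{gather*}
and fix the least $\ell$ for which
\begin{equation}\label{large}
\Lambda^{1/2}\geq 32\,n\,(2\beta D^2E)^{3/2}/\gamma.
\end{equation}
The right hand side is at most $25^nD^4(2n\ell)^{O(1)}$, so $\ell=O(n+\log D)$. Note that $\Lambda\geq(2nD)^2$ and $\Lambda^{-2}\leq\gamma/(4n)$. We will use the following fact twice:
\begin{equation}\label{modulus}
\text{\parbox{0.8\textwidth}{Given at most $nk^2$ nonzero integers of absolute value less than $\beta^n$, some integer $1\leq p\leq R$ divides none of them.}}
\end{equation}
Indeed their product is less than $2^R$ in absolute value, while ${\rm lcm}(1,\dots,R)\geq 2^R$ for $R\geq 7$ by~\cite{N}.

A \emph{node of level $j$} is a point $a\in\prod_{i\leq j}\tau_i\zz$. Its \emph{labels} are $b_i(a)=(a_i/\tau_i\bmod\beta)\in\{0,\dots,\beta-1\}$ and its \emph{codes} are $t_i(a)=\sum_{i'\leq i}\beta^{i'-1}b_{i'}(a)$, for $i\leq j$. Let $G$ be the set of nodes of level $n$ in $[-\Lambda,\Lambda]^n$. It has the stated size. For $1\leq j\leq n$ and $1\leq p\leq R$ take functions $g_{j,p}:\zz/p\rightarrow[0,\delta\tau_j^2/(4R)]$, to be chosen below, and put
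\[h_j(a)=\sum_{p=1}^Rg_{j,p}(t_j(a))\in[0,\delta\tau_j^2/4],\qquad h=h_1+\dots+h_n.\]

Let $q$ be admissible, with minimum $q_{\min}$ attained at $y$, so that $|y_j|\leq nD$. Write $Q=W^T{\rm diag}(\kappa_1,\dots,\kappa_n)W$ with $W$ lower triangular and unipotent, and let $M=W^{-1}$. Then
\[q=q_{\min}+\sum_j\kappa_jw_j^2,\qquad (w_1,\dots,w_n)^T:=W(x-y),\]
and $w_j$ depends only on $x_1,\dots,x_j$. From $\delta I\preceq Q\preceq I$ and $M^TQM={\rm diag}(\kappa_j)$ we get $\delta\leq\kappa_j\leq 1$, and all entries of $W$ and $M$ are at most $D$ in absolute value.

For a node $a$ of level $j-1$ and a label $b$, the \emph{child} $a*b$ is the unique extension of $a$ to level $j$ with last label $b$ and with $w_j\in[-\beta\tau_j/2,\beta\tau_j/2)$. For a node $a$ of level $j$ let
\[\cost(a)=\kappa_j\min(w_j(a)^2,\tau_j^2)+h_j(a),\]
and let $V(a)$ be the sum of the costs of its prefixes of levels $1,\dots,j$. Let $\A_0$ consist of the empty node and put $\mu_0=0$. Recursively, let $\mu_j$ be the least value of $V$ on the children of nodes in $\A_{j-1}$, and let $\A_j$ be the set of those children with $V\leq\mu_j+\gamma_j$.

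\begin{lemma}\label{tree} The functions $g_{j,p}$ can be chosen so that for every admissible $q$ and every $j$:
\begin{enumerate}
\item\label{alive} The nodes $a\in\A_j$ have distinct codes $t_j(a)$, and $|w_i(a)|\leq\tau_i$, $|a_i|\leq\Lambda$ for $i\leq j$.
\item\label{mu} $\mu_n\leq\mu_j+\tau_{j+1}^2$.
\item\label{few} $|\A_j|<k$.
\end{enumerate}
\end{lemma}
\begin{proof} (\ref{alive}.) Nodes of $\A_j$ are determined by their labels. Every node of level $j-1$ has a child with $|w_j|\leq\tau_j/2$, whose cost is at most $\kappa_j\tau_j^2/2$. A child with $|w_j|\geq\tau_j$ costs at least $\delta\tau_j^2/2>\gamma_j$ more, so it is not in $\A_j$. Finally $x=y+Mw$ gives $|a_i|\leq nD+D\leq\Lambda$.

(\ref{mu}.) By the previous paragraph $\mu_i\leq\mu_{i-1}+\tau_i^2/2$. Sum over $i>j$.

(\ref{few}.) Choose all values of the $g_{j,p}$ independently and uniformly. The numbers $\kappa_i$ and the non-leading coefficients of the $w_i$ form a list of at most $2n^2$ numbers in $[-\Lambda,\Lambda]$. Round them to multiples of $\Lambda^{-2n-4}$, obtaining $\kappa_i'$ and $w_i'$. There are at most $\Lambda^{16n^3}$ possible outcomes. On $\A_j$ we have $|w_i-w_i'|\leq\Lambda^{-2n-2}$. Hence $|w_i'|\leq2\tau_i$ there, and
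\[V'(a):=\sum_{i\leq j}\left(\kappa'_iw_i'(a)^2+h_i(a)\right)\]
differs from $V(a)$ by at most $2n\Lambda^{-2n-2}\leq\gamma_j$. So if $|\A_j|\geq k$ then, for some outcome, there are $k$ nodes with distinct codes and with all $|w_i'|\leq 2\tau_i$ whose values $V'$ are within $3\gamma_j$ of each other.

Fix $j$ and an outcome. At most $5^n$ nodes satisfy $|w_i'|\leq2\tau_i$ for all $i\leq j$. Fix $k$ of them with distinct codes. By~(\ref{modulus}) the codes remain distinct modulo some $p\leq R$. Condition on all random values except the $k$ numbers $g_{j,p}(t_j(a))$. The $k$ values $V'(a)$ are then independent and uniform on intervals of length $\delta\tau_j^2/(4R)$. They are within $3\gamma_j$ of each other with probability at most $(24RD\gamma)^{k-1}=(25^n\beta)^{1-k}$. The total probability of failure is therefore at most
\[n\,\Lambda^{16n^3}\,5^{nk}\,(25^n\beta)^{1-k}\leq n\,\beta^{1-4n^3\ell}<1.\qedhere\]
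\end{proof}

We fix such a choice of the $g_{j,p}$ for the rest of the section.

\subsection{Registers.} For $s\in\zz$ let $[z]_s\in[0,\beta^s)$ be the remainder of $z\in\rr$ modulo $\beta^s$. The \emph{$s$-th digit} of $z$ is $([z]_{s+1}-[z]_s)/\beta^s$. The \emph{registers} are the following functions on $G$:
\begin{itemize}
\item the $s$-th digit of $x_j$, for $\tau_j\leq\beta^s\leq\Lambda$ (the lowest one is the label $b_j$);
\item the residue of $t_j$ modulo $p$, for $0\leq j\leq n$ and $1\leq p\leq R$.
\end{itemize}
Let $\mathcal{Z}$ consist of the subsets of $G$ obtained by prescribing the values of at most twelve registers. This family does not depend on $q$, and its size is polynomial in $n$ and $\ell$. Call a function \emph{simple} if it is determined by at most four registers, and write $f\geS g$ if $f-g\in\Sigma$. The cone $\Sigma$ contains every nonnegative function determined by three simple functions. It also contains $(w-\sigma)^2$ whenever $w$ is affine and $\sigma$ is determined by three simple functions.

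The next lemma says that $\Sigma$ can detect the rounding error of an affine function which is given by signed digits.

\begin{lemma}\label{digits} Let $\tau>0$ and let $w$ be an affine function such that on $G$
\[w=\phi+\sum_{s=1}^md_s+\sum_{\nu=1}^Ee_\nu,\]
where $\phi$, $d_s$ and $e_\nu$ are simple, $|\phi|\leq\beta\tau/2$, $d_s\in\beta^s\tau\zz$ and $|d_s|\leq0.6\,\beta^{s+1}\tau$. Then
\[w^2\geS\min(\phi^2,\tau^2)+\frac{\tau^{1/2}}{\beta}\sum_s|d_s|^{3/2}-\sum_\nu\left(2\tau|e_\nu|+6\sqrt{E\tau}\,|e_\nu|^{3/2}\right).\]
\end{lemma}
\begin{proof} By scaling assume $\tau=1$. Put
\[\sigma_0=\max(-1,\min(1,\phi)),\qquad F_0=\min(\phi^2,1)-2\sum_i|d_i|-2\sum_\nu|e_\nu|.\]
For $s\geq1$ let $\sigma_s=\frac14\beta^s\sgn(d_s)$ if $d_s\neq0$ and $\sigma_s=\sigma_0$ otherwise, and put
\[F_s=F_0+\frac{\beta^s}{8}|d_s|-\frac{\beta^s}{2}\Big(\sum_{i>s}|d_i|+\sum_{\nu:\,100E|e_\nu|>\beta^s}|e_\nu|\Big).\]
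We claim that $2\sigma_sw-\sigma_s^2\geq F_s$ for all $s\geq 0$ and for arbitrary real numbers $\phi,d_i,e_\nu$ satisfying the hypotheses, with $w$ their sum. If $s=0$ or $d_s=0$ this follows from $2\sigma_0\phi-\sigma_0^2\geq\min(\phi^2,1)$. Otherwise $|d_s|\geq\beta^s$. The terms $\phi$, the $d_i$ with $i<s$ and the $e_\nu$ with $100E|e_\nu|\leq\beta^s$ have total absolute value at most $0.62\,\beta^s$. The claim follows because
\[\frac{\beta^s}{2}\left(|d_s|-0.62\,\beta^s\right)-\frac{\beta^{2s}}{16}\geq 0.1275\,\beta^s|d_s|\geq 1+\frac{\beta^s}{8}|d_s|.\]

The difference $2\sigma_sw-\sigma_s^2-F_s$ is a sum of terms, each determined by $\phi$, $d_s$ and at most one further $d_i$ or $e_\nu$. (For $s=0$ omit $d_s$.) From each term subtract its minimum over the finitely many values of that further function. By the claim the sum of these minima is nonnegative, and it is determined by $\phi$ and $d_s$. So the difference lies in $\Sigma$. Adding $(w-\sigma_s)^2$ gives $w^2\geS F_s$.

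Now average, giving weight $100^{-s}$ to $F_s$ for $s\geq1$ and the remaining weight to $F_0$. Since $\beta=100^2$, the coefficient of $|d_i|$ is
\[\frac{100^i}{8}-\frac12\sum_{s=1}^{i-1}100^s-2\geq\frac{100^i}{11}\geq\frac{|d_i|^{1/2}}{\beta}.\]
The coefficient of $-|e_\nu|$ is at most $2+\frac12\sum100^s\leq2+6\sqrt{E|e_\nu|}$, where the sum is over the $s\geq1$ with $100^s<10\sqrt{E|e_\nu|}$. These last estimates compare simple functions, so they hold for $\geS$ as well.
\end{proof}

\subsection{The certificate.} Fix an admissible $q$. By Lemma~\ref{tree} and~(\ref{modulus}) there is a $p\leq R$ such that, for every $j$, the codes of the nodes in $\A_j$ are distinct modulo $p$. Choose maps $\pi_j:\zz/p\rightarrow\A_j$ with $\pi_j(t_j(a))=a$ for $a\in\A_j$. For $x\in G$ define
\[a^j=\pi_j(t_j(x)),\qquad c^j=a^{j-1}*b_j(x),\qquad\phi_j=w_j(c^j),\qquad J_j=\begin{cases}0&\text{if }c^j=a^j,\\1&\text{otherwise.}\end{cases}\]
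All four are determined by the two registers $t_{j-1}\bmod p$ and $b_j$. We say that $x$ \emph{jumps} at $j$ if $J_j=1$.

\begin{lemma}\label{halves} With this notation:
\begin{enumerate}
\item\label{path} $\sum_j\kappa_j\min(\phi_j^2,\tau_j^2)+h\geS\mu_n+\frac14\sum_j\gamma_jJ_j$.
\item\label{round} $\sum_j\kappa_jw_j^2\geS\sum_j\kappa_j\min(\phi_j^2,\tau_j^2)-\frac14\sum_j\gamma_jJ_j$.
\end{enumerate}
\end{lemma}
\begin{proof} (\ref{path}.) We first show that for all label strings and all $p'\leq R$,
\begin{align}
\sum_j\Big(\cost(c^j)-\frac12\gamma_jJ_j\Big)-\mu_n&\geq0,\label{pa}\\
\sum_j\Big(g_{j,p'}(t_j(x))-g_{j,p'}(t_j(c^j))+\frac{\gamma_jJ_j}{4R}\Big)&\geq0.\label{pb}
\end{align}
If there is no jump then the $c^j$ are the prefixes of a node of $\A_n$ with the same labels as $x$, and both inequalities are clear. Otherwise let $i$ be the first jump. Then $c^1,\dots,c^i$ are the prefixes of $c^i$ and have the same labels as $x$. We have $c^i\notin\A_i$, since otherwise $a^i=\pi_i(t_i(c^i))=c^i$. Costs are nonnegative and $\tau_{i+1}^2\leq\gamma_i/4$, so Lemma~\ref{tree} gives
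\[\sum_j\cost(c^j)\geq V(c^i)>\mu_i+\gamma_i\geq\mu_n+\frac34\gamma_i\geq\mu_n+\frac12\sum_{j\geq i}\gamma_j.\]
This is~(\ref{pa}). In~(\ref{pb}) the differences of values of $g_{j,p'}$ vanish for $j\leq i$. The others add up to at least $-\tau_{i+1}^2/R\geq-\gamma_i/(4R)$.

Each left hand side has the form $\sum_j\psi_j$, where $\psi_j$ is determined by $b_j$ and by the pair $u_{j-1}$ of residues of $t_{j-1}$ modulo $p$ and $p'$. These data also determine $u_j$. Let $\Phi_j(u)$ be the minimum of $\psi_1+\dots+\psi_j$ over the label strings with $u_j=u$, and let $\Phi_0=0$. Then
\[\sum_j\psi_j=\Phi_n(u_n)+\sum_j\big(\psi_j+\Phi_{j-1}(u_{j-1})-\Phi_j(u_j)\big)\]
is a sum of nonnegative simple functions, so it lies in $\Sigma$. Adding~(\ref{pa}) to the $R$ inequalities~(\ref{pb}) proves the claim.

(\ref{round}.) We expand $x_j-y_j$ in signed digits, using longer prefixes to locate the finer digits. Fix $j$. For $\beta\tau_j\leq\beta^s\leq\beta\Lambda$ let $i(s)$ be the largest $1\leq i<j$ with $D\tau_i\geq\beta^s$, or $0$ if there is none. Put
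\[\theta_s=y_j+\sum_{i=1}^{i(s)}M_{ji}\,w_i(a^{i(s)}).\]
Let $\xi_s$ be the $s$-th digit of $x_j$, let $\langle z\rangle_s\in[-\beta^s/2,\beta^s/2)$ be congruent to $z$ modulo $\beta^s$, and define
\[\rho_s=[x_j]_{s-1}+\langle\xi_{s-1}\beta^{s-1}-\theta_s\rangle_s.\]
Then $\rho_s\equiv x_j-\theta_s$ modulo $\beta^s$ and $|\rho_s|\leq0.51\,\beta^s$. At the lowest scale $\beta^s=\beta\tau_j$ we have $i(s)=j-1$ and $[x_j]_{s-1}=0$, so $\rho_s=\phi_j$. At the highest scale $\beta^s=\beta\Lambda$ we have $\theta_s=y_j$ and $|x_j-y_j|\leq2\Lambda$, so $\rho_s=x_j-y_j$. The difference $\rho_{s+1}-\rho_s$ is determined by $\xi_{s-1},\xi_s,\theta_s,\theta_{s+1}$. For $\beta\tau_j\leq\beta^s\leq\Lambda$ there are two cases.

If $\beta^s$ is not of the form $D\tau_i$ with $1\leq i<j$ then $\theta_s=\theta_{s+1}$, and we put $d_{j,s}=\rho_{s+1}-\rho_s$.

If $\beta^s=D\tau_i$ with $1\leq i<j$ then $i(s)=i$ and $i(s+1)=i-1$. We write
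\[\rho_{s+1}-\rho_s-M_{ji}\phi_i=d_{j,s}+f_{j,i},\]
where $f_{j,i}=0$ if $J_i=0$ and $d_{j,s}=0$ if $J_i=1$. When $J_i=0$ we have $a^i=a^{i-1}*b_i$, so $\theta_s-\theta_{s+1}=M_{ji}\phi_i$, and $|M_{ji}\phi_i|\leq D\tau_i=\beta^s$ by Lemma~\ref{tree}. When $J_i=1$ we still have $|M_{ji}\phi_i|\leq\beta^{s+1}/2$.

In both cases the functions just defined are simple and satisfy
\[d_{j,s}\in\beta^s\zz,\qquad|d_{j,s}|\leq0.6\,\beta^{s+1},\qquad|f_{j,i}|\leq2\beta D\,\tau_iJ_i.\]
Summing over $s$ gives $x_j-y_j=\sum_{i\leq j}M_{ji}\phi_i+\sum_sd_{j,s}+\sum_{i<j}f_{j,i}$. Multiplying by $W$ we obtain
\[w_j=\phi_j+\sum_sd_{j,s}+\sum_{i<j}\sum_sW_{ji}\,d_{i,s}+\sum_{i<i'\leq j}W_{ji'}\,f_{i',i}.\]
Apply Lemma~\ref{digits} with $\tau=\tau_j$, taking as the $e_\nu$ the at most $E$ terms of the last two sums. Each of them satisfies $|e_\nu|\leq2\beta D^2z$, where $z$ is $|d_{i,s}|$ or $\tau_iJ_i$ for some $i<j$. Since $z=0$ or $z\geq\tau_i\geq\Lambda\tau_j$, inequality~(\ref{large}) gives
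\[2\tau_j|e_\nu|+6\sqrt{E\tau_j}\,|e_\nu|^{3/2}\leq8\sqrt{E}\,(2\beta D^2)^{3/2}\Lambda^{-1/2}\tau_i^{1/2}z^{3/2}\leq\frac{\gamma}{4nE}\,\tau_i^{1/2}z^{3/2}.\]
Both sides are simple, so this holds for $\geS$ too. Multiply the conclusion of Lemma~\ref{digits} by $\kappa_j\leq 1$ and sum over $j$. There are at most $nE$ error terms in all, so each $z$ is charged at most $\frac\gamma4\tau_i^{1/2}z^{3/2}$. For $z=|d_{i,s}|$ this is covered by the positive term $\kappa_i\beta^{-1}\tau_i^{1/2}z^{3/2}$, because $\kappa_i/\beta\geq\gamma$. For $z=\tau_iJ_i$ it equals $\frac14\gamma_iJ_i$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{grid}] Adding the two parts of Lemma~\ref{halves} gives $q+h\geS q_{\min}+\mu_n$. By Lemma~\ref{tree} a node of $\A_n$ with $V=\mu_n$ lies in $G$, and $q+h$ equals $q_{\min}+\mu_n$ there. Hence $\min_G(q+h)=q_{\min}+\mu_n$. This proves part~(\ref{cert}), since $\Sigma$ contains the nonnegative constants. Part~(\ref{close}) follows from $\mu_n\leq\tau_1^2\leq\delta$.
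\end{proof}

\section{Approximating SDR sets by polytopes.}\label{Poly}

Let $\mathcal{D}_r(\eps)=\{X\in\Sy^r:\tr X=1,\ X\succeq\eps I\}$.

\begin{theorem}\label{main} There is an absolute constant $C$ such that for every $r\geq2$:
\begin{enumerate}
\item\label{psd} For $0<\eps\leq1/(2r)$ there is a polytope $P_{r,\eps}$ with
\[\mathcal{D}_r(\eps)\subseteq P_{r,\eps}\subseteq\mathcal{D}_r(0)\qquad\text{and}\qquad N_r(P_{r,\eps})\leq\left(r+\log\tfrac1\eps\right)^C.\]
It has at most $2^{Cr^2(r+\log(1/\eps))}$ facets.
\item\label{body} Let $K$ be a convex body with centroid at the origin and with an $(r,M)$-lift. For $0<\eps<1$ there is a polytope $P$ with
\[(1-\eps)K\subseteq P\subseteq K\qquad\text{and}\qquad N_r(P)\leq M\left(r+\log\tfrac M\eps\right)^C.\]
\end{enumerate}
\end{theorem}
\begin{proof} (\ref{psd}.) Let $\delta=\eps/r$ and $\alpha_n=(r-n)\delta$. For $1\leq n<r$ let $G_n,h_n,\Sigma_n$ be given by Theorem~\ref{grid} in dimension $n$. Write $X^{(n)}$ for the leading $n\times n$ submatrix of $X$ and put
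\[q_{n,X}(x)=(x,1)^T\big(X^{(n+1)}-\alpha_{n+1}I\big)(x,1).\]
Define $P_{r,\eps}$ by the linear conditions $\tr X=1$, $X_{ii}\geq0$, $|X_{ij}|\leq1$, $X_{11}\geq\alpha_1$ and
\begin{equation}\label{gridineq}
q_{n,X}(x)+h_n(x)\geq\delta\qquad\text{for }1\leq n<r\text{ and }x\in G_n.
\end{equation}
This gives the bound on the number of facets. If $X\in\mathcal{D}_r(\eps)$ then $q_{n,X}\geq\eps-\alpha_{n+1}\geq\delta$, so $X\in P_{r,\eps}$.

Conversely let $X\in P_{r,\eps}$. We show by induction that $X^{(n)}\succeq\alpha_nI$, the case $n=1$ being one of the conditions. If this holds for some $n<r$ then $X^{(n)}\preceq I$, because its trace is at most one. So $q_{n,X}$ is $\delta$-admissible. By~(\ref{gridineq}) and Theorem~\ref{grid} part~(\ref{close}) it is nonnegative on $\rr^n$, that is, $X^{(n+1)}\succeq\alpha_{n+1}I$. For $n=r$ we get $X\succeq0$.

Now replace~(\ref{gridineq}) by the conditions $q_{n,X}+h_n-\delta\in\Sigma_n$. They imply~(\ref{gridineq}). They also hold on $P_{r,\eps}$ by Theorem~\ref{grid} part~(\ref{cert}), as we have just seen that $q_{n,X}$ is admissible there. Membership in $\Sigma_n$ is expressed by linear equations and one block of size $n+1\leq r$ for each $Z\in\mathcal{Z}$. This is the required lift.

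(\ref{body}.) Let $d=\dim K$ and let $\pi,L_1,\dots,L_M$ be the lift. Since $K$ is bounded, $d\leq Mr^2$. Choose a finite set $Y$ of feasible points with $\pi(\conv Y)\supseteq(1-\eps/2)K$ and replace $U$ by the affine hull of $Y$. Compress each $L_i$ to the range of $\sum_{y\in Y}L_i(y)$ and pad it with an identity matrix. This does not change the feasible points of the new $U$. By Lemma~\ref{basic} we may assume that $\tr L_i\leq r$ on $\conv Y$ and that $L_i(y_i)=I$ for some $y_i\in\conv Y$. The average $y_0$ of the $y_i$ satisfies $L_i(y_0)\succeq I/M$ for all $i$.

Let $\eta=\eps/(2d+2)$, let $\Pi$ be the cone over $P_{r,\eta/(Mr)}$ and put
\[P=\pi\left(\{y\in U:L_i(y)\in\Pi\text{ for all }i\}\right).\]
This is a polyhedron contained in $K$, hence a polytope, and $N_r(P)\leq M\,N_r(\Pi)$. For $y\in\conv Y$ the matrix $L_i((1-\eta)y+\eta y_0)$ has trace at most $r$ and eigenvalues at least $\eta/M$, so it lies in $\Pi$. Thus $P\supseteq(1-\eta)(1-\eps/2)K+\eta\,\pi(y_0)$. A convex body centered at its centroid satisfies $-K\subseteq dK$, so
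\[(1-\eps)K-\eta\,\pi(y_0)\subseteq(1-\eps+d\eta)K\subseteq(1-\eta)(1-\eps/2)K.\]
Therefore $(1-\eps)K\subseteq P$.
\end{proof}

\begin{remark} Part~(\ref{body}) applies to any SDR approximation of a convex body, in particular to the schemes for linearization functors in~\cite[Section 4]{V}. Each of them can be made polyhedral without changing its block size.
\end{remark}

\section{Approximating convex hulls of polynomial images with small blocks.}\label{Lower}

In this section $V$ is a space of polynomials in $n\geq2$ variables which contains the affine functions. We put $\dim V=r+1$, let $v(x)\in\rr^{r+1}$ be the vector formed by a basis of $V$, and let $\Omega=[0,1]^n$. The letters $c,C$ denote positive constants which depend only on $v$ and may change from line to line.

\begin{theorem}\label{lower} Let $0<\eps\leq 1$ and let $K\subseteq\Sy^{r+1}$ be a convex set. Suppose that $X\succeq-\eps I$ for all $X\in K$, and that $v(x)v(x)^T$ is within $\eps$ of $K$ in operator norm for all $x\in\Omega$. Then $N_r(K)\geq c\,\eps^{-c}$.
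\end{theorem}

As in Averkov's theorem~\cite{Av}, the reason is that $r$ points always lie on a hypersurface from $V$. We replace his use of Ramsey's theorem by an iteration of bounded length. Its analytic input is the $L^2$ smoothing property of averages over lines. Estimates of this kind are central in the work of Lafforgue~\cite{L} and, in discrete form, of Hatami, Hosseini and Lovett~\cite{HHL}.

Write $x=(z,t)\in\rr^{n-1}\times\rr$. A change of basis alters $\eps$ by a constant factor, so we may assume that the basis is $1,t,m_1,\dots,m_{r-1}$ with $m_1=z_1$. Put $g_a=t+\sum_\mu a_\mu m_\mu$. Fix $\alpha>0$ such that, for $a\in[0,\alpha]^{r-1}$, we have $|g_a-t|\leq\frac12$ and $|\partial_tg_a-1|\leq\frac12$ on $[0,1]^{n-1}\times[-3,3]$. Let $Y=[0,\alpha]^{r-1}\times[-2,2]$. For $y=(a,b)\in Y$ put
\[w(x,y)=g_a(x)-b.\]
For $z\in[0,1]^{n-1}$ the equation $w=0$ has a unique solution $t=t(y,z)$ in $[-3,3]$, and it is analytic in $(y,z)$.

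\begin{lemma}\label{incidence} For measurable sets $S\subseteq\Omega$ and $T\subseteq Y$ let
\[\Gamma(s)=\int_{[0,\alpha]^{r-1}}\int_S1_T(a,g_a(x)-s)\,dx\,da.\]
\begin{enumerate}
\item\label{smooth} $|\Gamma(s)-\Gamma(0)|\leq C\sqrt{|s|}$.
\item\label{tuples} There is a subset of $S^r$ of measure at least $c\,\Gamma(0)^C$, each of whose elements $(x_1,\dots,x_r)$ satisfies $w(x_1,y)=\dots=w(x_r,y)=0$ for some $y\in T$.
\end{enumerate}
\end{lemma}
\begin{proof} (\ref{smooth}.) Let $f,g$ be bounded functions on $\rr^2$ with bounded support, and let hats denote the Fourier transform in the second variable. Then
\[\iiint f(z,t)\,g(a,t+az-s)\,dt\,dz\,da=\int e^{-2\pi i\xi s}\iint e^{2\pi i\xi az}\,\overline{\hat f(z,\xi)}\,\hat g(a,\xi)\,dz\,da\,d\xi.\]
By Plancherel's theorem the inner double integral is at most $|\xi|^{-1/2}\|\hat f(\cdot,\xi)\|_2\|\hat g(\cdot,\xi)\|_2$ in absolute value. Also $|e^{-2\pi i\xi s}-1|\leq4\sqrt{|\xi s|}$. By Cauchy--Schwarz the left hand side differs from its value at $s=0$ by at most $4\sqrt{|s|}\,\|f\|_2\|g\|_2$. In $\Gamma(s)$ fix all variables except $z_1,t,a_1$ and replace $t$ by the new variable $g_a(x)-a_1z_1$. The Jacobian lies in $[\frac12,\frac32]$, so we get an integral of the above form with $\|f\|_2,\|g\|_2\leq C$. Now integrate over the other variables.

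(\ref{tuples}.) Let $S_y=\{z:(z,t(y,z))\in S\}$. Changing variables from $t$ to $b$ gives $\Gamma(0)\leq2\int_T|S_y|\,dy$. By H\"older's inequality the set
\[\mathcal{W}=\{(y,z^1,\dots,z^r):y\in T,\ z^j\in S_y\}\]
has measure at least $c\,\Gamma(0)^r$. Consider the map $\Psi$ sending $(y,z^1,\dots,z^r)$ to the tuple of points $x_j=(z^j,t(y,z^j))$. Both spaces have dimension $rn$. Implicit differentiation shows that the Jacobian of $\Psi$ is
\[\Delta=\pm\det\big(1,m_1(x_j),\dots,m_{r-1}(x_j)\big)_{j=1}^r\Big/\prod_j\partial_tg_a(x_j).\]
Where $\Delta\neq0$ the linear equations $g_a(x_j)=b$ determine $y$, so $\Psi$ is injective there.

We claim that $\Delta$ is not identically zero. The multiples of the polynomials $g_a-b$ fill a subset of $V$ with nonempty interior. Since $V$ contains $1$ and $n\geq2$ coordinates, Bertini's theorem~\cite[Th\'eor\`eme 6.3]{J} shows that for generic $y$ the polynomial $g_a-b$ is irreducible. It also has maximal degree in $V$. An element of $V$ vanishing on the graph of $t(y,\cdot)$ is then divisible by $g_a-b$, and so is a constant multiple of it. Hence $1,m_1,\dots,m_{r-1}$ are linearly independent on this graph, which proves the claim.

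Thus $\Delta$ is a nonzero analytic function on a neighborhood of a compact box. By the \L ojasiewicz inequality the subset of the box where $|\Delta|\leq s$ has measure at most $Cs^c$. For a suitable $s\geq c|\mathcal{W}|^C$ this is at most $|\mathcal{W}|/2$. The image under $\Psi$ of the rest of $\mathcal{W}$ has measure at least $s|\mathcal{W}|/2$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{lower}] Let $\hat y$ be the coefficient vector of $w(\cdot,y)$. The function $X\mapsto\hat y^T(X+\eps I)\hat y$ is nonnegative on $K$. Evaluate it at a point of $K$ near $v(x)v(x)^T$ and apply Lemma~\ref{basic}. After multiplying $\eps$ by a constant we obtain $A_i(x),B_i(y)\in\Sy^r_+$ with
\begin{equation}\label{approx}
\Big|w(x,y)^2-\sum_{i=1}^N\langle A_i(x),B_i(y)\rangle\Big|\leq\eps\qquad\text{on }\Omega\times Y,
\end{equation}
where $N=N_r(K)+1$. By uniform continuity of $w$ we may assume that the $A_i$ and $B_i$ are step functions. We suppose that $\eps$ is small and that $N\leq\eps^{-c_0}$ for a small constant $c_0>0$, and derive a contradiction.

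Let $\rho=\eps^{1/8}$. For $x\in\Omega$ and $a\in[0,\alpha]^{r-1}$ the point $y=(a,g_a(x)-\rho)\in Y$ has $w(x,y)=\rho$. So for some $i$
\begin{equation}\label{resp}
\langle A_i(x),B_i(y)\rangle\geq\rho^2/(2N).
\end{equation}
By averaging there are a single index $i$ and a set $S_0\subseteq\Omega$ with $|S_0|\geq1/(2N)$ such that, for each $x\in S_0$, inequality~(\ref{resp}) holds for at least a fraction $1/(2N)$ of the $a$.

Compress this block to the span of the ranges of the $A_i(x)$, padding $A_i$ with an identity matrix and $B_i$ with zeros. Apply Lemma~\ref{basic} part~(\ref{scale}) to the values of $A_i$ and the inverse congruence to $B_i$. Then $A_i(x)\preceq rI$ and $\tr B_i(y)\leq\max_x\langle A_i(x),B_i(y)\rangle\leq C$. Put $A=A_i+\eps I$ and $B=B_i$. By~(\ref{approx}),
\begin{equation}\label{zero}
\langle A(x),B(y)\rangle\leq C\eps\qquad\text{whenever }w(x,y)=0.
\end{equation}

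\emph{Claim.} Let $S\subseteq S_0$ satisfy $|S|\geq CN\sqrt\rho$, and let $\E$ be a matrix with $A(x)\preceq\E$ on $S$. Then there are $S'\subseteq S$ and $\E'$ with $A(x)\preceq\E'$ on $S'$ and
\[|S'|\geq c\,(|S|/N)^C,\qquad\det\E'\leq C\eps^{1/(2r)}\det\E.\]

A congruence preserves the pairings and the ratio of the determinants, so we may assume $\E=I$. Let $T=\{y\in Y:\tr B(y)\geq\rho^2/(2N)\}$. By~(\ref{resp}) we have $\Gamma(\rho)\geq c|S|/N$. Lemma~\ref{incidence} gives $\Gamma(0)\geq c|S|/N$, and then a set of tuples in $S^r$ of measure $\omega\geq c(|S|/N)^C$ which lie on hypersurfaces $w(\cdot,y)=0$ with $y\in T$. For such a tuple let $e$ be a top unit eigenvector of $B(y)$. By~(\ref{zero}) we have $e^TA(x_j)e\leq CN\eps/\rho^2\leq\eps^{1/2}$ for all $j$. Since also $A(x_j)\preceq I$, these tuples satisfy
\begin{equation}\label{det}
\det\big(A(x_1)+\dots+A(x_r)\big)\leq r^r\eps^{1/2}=\eta^r,\qquad\text{where }\eta:=r\eps^{1/(2r)}.
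\end{equation}

For an arbitrary tuple define successively a unit vector $e_j$ orthogonal to $u_1,\dots,u_{j-1}$, chosen as a function of these vectors, and then $u_j=A(x_j)e_j/(e_j^TA(x_j)e_j)^{1/2}$. By Cauchy--Schwarz $u_ju_j^T\preceq A(x_j)$. The distance from $u_j$ to the span of $u_1,\dots,u_{j-1}$ is at least $e_j^Tu_j$. Hence the determinant in~(\ref{det}) is at least $\prod_je_j^TA(x_j)e_j$. So for some $j$ the inequality $e_j^TA(x_j)e_j\leq\eta$ holds on a subset of $S^r$ of measure at least $\omega/r$. The vector $e_j$ depends only on $x_1,\dots,x_{j-1}$. By Fubini's theorem there is a unit vector $e$ for which
\[S'=\{x\in S:e^TA(x)e\leq\eta\}\]
has measure at least $\omega/r$. On $S'$ we have $A(x)\preceq\E':=2(\eta\,ee^T+I-ee^T)$, and $\det\E'=2^r\eta$. This proves the claim.

Starting from $S_0$ and $\E=(r+1)I$, apply the claim $2r^2+1$ times. All the sets obtained have measure at least $cN^{-C}$, so its hypothesis holds at every step if $c_0$ and $\eps$ are small enough. The last set is nonempty and the last matrix has determinant at most $C\eps^{r+1/(2r)}$. This matrix dominates some $A(x)\succeq\eps I$, so its determinant is at least $\eps^r$. For small $\eps$ this is a contradiction.
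\end{proof}

\begin{remark} If $V$ consists of the polynomials of degree at most $d$, the theorem says that the moment matrices of order $d$ in $n\geq2$ variables cannot be approximated cheaply by blocks of size less than $\binom{n+d}{d}$. The hypothesis $n\geq2$ is needed: by~\cite{BN} the cone $\Sy^2_+$ is approximated within $\eps$ by a lift with $O(\log(1/\eps))$ linear inequalities.
\end{remark}

\section{Linearization functors on polyhedral cones.}\label{Functors}

For $p\geq 2$ and large $m$ let $\Pi_p\subseteq\Sy^p_+$ be the polyhedral cone over $P_{p,2^{-m}}$. By Theorem~\ref{main} and Lemma~\ref{basic}, both $N_p(\Pi_p)$ and $N_p(\Pi_p^*)$ are $m^{O(1)}$. In the next theorem $m\rightarrow\infty$ and all other parameters are fixed.

\begin{theorem}\label{hier} The block size hierarchy has the following exponential gaps on polyhedra.
\begin{enumerate}
\item\label{strict} For every $r\geq2$ the polytopes $P_m=P_{r+1,2^{-m}}$, of dimension $\binom{r+2}{2}-1$, satisfy
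\[N_{r+1}(P_m)=m^{O(1)}\qquad\text{and}\qquad N_r(P_m)=2^{\Theta(m)}.\]
\item\label{tensor} If $k\geq2$ and $r<p_1\cdots p_k$ then $N_r(\Pi_{p_1}\otimes\dots\otimes\Pi_{p_k})=2^{\Omega(m)}$. If $r<p_1p_2$ then $N_r(\Hom(\Pi_{p_1},\Pi_{p_2}^*))=2^{\Omega(m)}$.
\item\label{sym} If $p\geq3$, $k\geq1$ and $r<\binom{p+k-1}{k}$ then $N_r(\Sym^k(\Pi_p))=2^{\Omega(m)}$.
\end{enumerate}
\end{theorem}
\begin{proof} Let $\eps=2^{-m}$. For every $u\in\rr^p$ the cone $\Pi_p$ contains $uu^T+2\eps|u|^2I$. For bounded $u$ this is within $O(\eps)$ of $uu^T$. Since $N_r$ is nonincreasing in $r$, it suffices in each case to treat the largest $r$.

(\ref{strict}.) The upper bounds are Theorem~\ref{main}, because $N_r(P_m)$ is at most the number of facets. For the lower bound apply Theorem~\ref{lower} to $\Pi_{r+1}$, with $V$ the affine functions of $r$ variables, and use $N_r(\Pi_{r+1})\leq N_r(P_m)+1$.

(\ref{tensor}.) The Kronecker product maps the tensor product linearly into the PSD cone of size $p_1\cdots p_k$. The image comes within $O(\eps)$ of $v(x)v(x)^T$ for $x\in\Omega$, where $v(x)=(1,x^1)\otimes\dots\otimes(1,x^k)$ and $x^i\in\rr^{p_i-1}$. The entries of $v$ are linearly independent and span a space containing the affine functions of at least two variables, so Theorem~\ref{lower} applies. The second claim follows from Lemma~\ref{basic}, as $\Hom(\Pi_{p_1},\Pi_{p_2}^*)$ is the dual of the closed cone $\Pi_{p_1}\otimes\Pi_{p_2}$.

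(\ref{sym}.) Send $X_1\cdots X_k$ to the compression of $X_1\otimes\dots\otimes X_k$ to the symmetric tensors. This is symmetric and multilinear in the $X_i$, so it maps $\Sym^k(\Pi_p)$ linearly into the PSD cone of size $\binom{p+k-1}{k}$. Apply Theorem~\ref{lower} with $v(x)$ the coordinates of $(1,x)^{\otimes k}$ in an orthonormal basis of the symmetric tensors.
\end{proof}

\begin{remark} The bound $r<p_1p_2$ cannot be relaxed in general as a statement about approximations. By a theorem of Calder\'on~\cite{Ca}, the cone $\Sy^p_+\otimes\Sy^2_+$ is described by one block of size $2p$ (see~\cite[Section 6]{V}). The proof of part~(\ref{tensor}) shows that $2p$ is the least block size with which it can be approximated using ${\rm polylog}(1/\eps)$ blocks.
\end{remark}

\begin{remark} Because Theorem~\ref{main} is polynomial in $r$, it also applies when the block size grows. Let $\mathcal{B}=\mathcal{D}_r(0)-I/r$. Song and Parrilo~\cite[Section 5]{SP} prove that every convex set $K$ with $\mathcal{B}\subseteq K\subseteq2\mathcal{B}$ has $N_k(K)\geq\exp(c\min(\sqrt r,r/k))$ for an absolute constant $c>0$. The polytope $2(P_{r,1/(2r)}-I/r)$ is such a set. It has a semidefinite lift of total size $r^{O(1)}$, and it needs $\exp(c\sqrt r)$ blocks of size at most $\sqrt r$.
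\end{remark}

\begin{thebibliography}{99}
\bibitem{Av} G. Averkov, \emph{Optimal size of linear matrix inequalities in semidefinite approaches to polynomial optimization}, SIAM J. Appl. Algebra Geom. 3 (2019).
\bibitem{Avi} A. Avizienis, \emph{Signed-digit number representations for fast parallel arithmetic}, IRE Trans. Electronic Computers EC-10 (1961).
\bibitem{BN} A. Ben-Tal, A. Nemirovski, \emph{On polyhedral approximations of the second-order cone}, Math. Oper. Res. 26 (2001).
\bibitem{BFPS} G. Braun, S. Fiorini, S. Pokutta, D. Steurer, \emph{Approximation limits of linear programs (beyond hierarchies)}, Math. Oper. Res. 40 (2015).
\bibitem{BDP} J. Bri\"et, D. Dadush, S. Pokutta, \emph{On the existence of 0/1 polytopes with high semidefinite extension complexity}, Math. Program. 153 (2015).
\bibitem{Ca} A. P. Calder\'on, \emph{A note on biquadratic forms}, Linear Algebra Appl. 7 (1973).
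\bibitem{F1} H. Fawzi, \emph{On representing the positive semidefinite cone using the second-order cone}, Math. Program. 175 (2019).
\bibitem{F2} H. Fawzi, \emph{On polyhedral approximations of the positive semidefinite cone}, Math. Oper. Res. 46 (2021).
\bibitem{F3} H. Fawzi, \emph{The set of separable states has no finite semidefinite representation except in dimension $3\times2$}, Comm. Math. Phys. 386 (2021).
\bibitem{FGPRT} H. Fawzi, J. Gouveia, P. Parrilo, R. Robinson, R. Thomas, \emph{Positive semidefinite rank}, Math. Program. 153 (2015).
\bibitem{FP} H. Fawzi, P. Parrilo, \emph{Exponential lower bounds on fixed-size psd rank and semidefinite extension complexity}, arXiv:1311.2571.
\bibitem{FSP} H. Fawzi, J. Saunderson, P. Parrilo, \emph{Sparse sum-of-squares certificates on finite abelian groups}, arXiv:1503.01207.
\bibitem{FiP} U. Fincke, M. Pohst, \emph{Improved methods for calculating vectors of short length in a lattice, including a complexity analysis}, Math. Comp. 44 (1985).
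\bibitem{GPT} J. Gouveia, P. Parrilo, R. Thomas, \emph{Lifts of convex sets and cone factorizations}, Math. Oper. Res. 38 (2013).
\bibitem{HHL} H. Hatami, K. Hosseini, S. Lovett, \emph{Sign rank vs discrepancy}, Computational Complexity Conference (2020).
\bibitem{J} J.-P. Jouanolou, \emph{Th\'eor\`emes de Bertini et applications}, Birkh\"auser, 1983.
\bibitem{KR} R. Karp, M. Rabin, \emph{Efficient randomized pattern-matching algorithms}, IBM J. Res. Develop. 31 (1987).
\bibitem{L} V. Lafforgue, \emph{Un renforcement de la propri\'et\'e (T)}, Duke Math. J. 143 (2008).
\bibitem{LRS} J. Lee, P. Raghavendra, D. Steurer, \emph{Lower bounds on the size of semidefinite programming relaxations}, STOC (2015).
\bibitem{MRC} R. K. Martin, R. Rardin, B. Campbell, \emph{Polyhedral characterization of discrete dynamic programming}, Oper. Res. 38 (1990).
\bibitem{MVV} K. Mulmuley, U. Vazirani, V. Vazirani, \emph{Matching is as easy as matrix inversion}, Combinatorica 7 (1987).
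\bibitem{N} M. Nair, \emph{On Chebyshev-type inequalities for primes}, Amer. Math. Monthly 89 (1982).
\bibitem{S} C. Scheiderer, \emph{Spectrahedral shadows}, SIAM J. Appl. Algebra Geom. 2 (2018).
\bibitem{SP} D. Song, P. Parrilo, \emph{On approximations of the PSD cone by a polynomial number of smaller-sized PSD cones}, arXiv:2105.02080.
\bibitem{V} M. Velasco, \emph{Linearization functors on real convex sets}, arXiv:1203.0946.
\end{thebibliography}

\end{document}
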